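# Raz's parallel repetition theorem fails for three players

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raz's theorem bounds the value of a repeated two-player game in terms of the value of one copy, the answer size and the number of repetitions. We show that no such bound tending to zero exists for three or more players. There are three-player games with fixed answer alphabets, $O(\log n)$-bit questions and value at most $719/720$ whose $n$-fold repetition has value at least $1/200$. With four players, the failure occurs for binary XOR games and extends to the entangled and commuting-operator values. We also construct a single five-player game, with Cantor question sets and value below one, whose repetitions all have value at least $1/5$.

## 1. Introduction

In a one-round game $G$, a referee draws a tuple of questions and sends one to each player. The players answer without communicating, and the referee accepts or rejects. The *value* $\operatorname{val}(G)$ is the supremum of the acceptance probability over deterministic (measurable) strategies. In $G^{\otimes n}$ the players receive $n$ independent copies at once and must win all of them.

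The *commuting-operator value* $\operatorname{val}_{\rm qc}$ lets the players measure a shared unit vector, using measurements from mutually commuting von Neumann algebras. The usual entangled value lies between $\operatorname{val}$ and $\operatorname{val}_{\rm qc}$.

### The problem and previous results

Let $G$ be a two-player game with answer set $\mathcal A$ and $\operatorname{val}(G)\le1-\varepsilon$. Raz's theorem [18], in Holenstein's form [13], states that
$$\operatorname{val}(G^{\otimes n})\le \exp\big(-c\,\varepsilon^3n/\log|\mathcal A|\big).\tag{1}$$
The bound does not depend on the number of questions. This is what makes it useful for PCPs and interactive proofs. Some dependence on $|\mathcal A|$ is necessary [10]. The entangled two-player analogue was proved in 2026 by OpenAI and sharpened by Song; see [15].

Whether (1) extends to more players has been open. The best results I know are the following.

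- Verbitsky [19] proved that $\operatorname{val}(G^{\otimes n})\to0$ for every finite game of value below one. The rate depends on the number of questions.
- Bounds independent of the number of questions hold for free games [7], anchored games [2] and expanding games [9].
- Dinur, Harsha, Venkat and Yuen [9] proved exponential decay for *connected* games, which include all games of full support. Their exponent is polynomial in the least question probability. They raise the possibility that it can be made independent of the size of the game, as in (1).
- Braverman and Minzer [6] recently proved exponential decay for all finite multiplayer XOR games over finite abelian groups, with an exponent depending on the game.
- The known slowly decaying classical examples [12, 17] use answer alphabets that grow with $n$. The counterexample of Holmgren and Yang [14] concerns the no-signalling value.

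### New results

We answer the question in the negative.

**Theorem 1.** For every $N\ge2$ there is a three-player game $G_N$, with questions of $O(\log N)$ bits and answer alphabets of sizes $2500,50,50$, such that
$$\operatorname{val}(G_N)\le 1-\tfrac1{720},\qquad \operatorname{val}(G_N^{\otimes n})\ge\tfrac1{200}\quad\text{for all }n\le\sqrt N .$$

Adding idle players gives the same for any larger number of players. So for three or more players, no bound depending only on $\varepsilon$, $|\mathcal A|$ and $n$ can tend to zero, however slowly. The question of [9] about connected games also has a negative answer.

**Corollary 2.** There are three-player games $G_N'$ of full support, with the same alphabets and all question probabilities at least $N^{-O(1)}$, such that $\operatorname{val}(G_N')\le1-1/1440$ and
$$\operatorname{val}\big((G_N')^{\otimes n}\big)\ge400^{-\lceil n/\lfloor\sqrt N\rfloor\rceil}\quad\text{for all }n.$$

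With infinite question sets, even Verbitsky's theorem fails.

**Theorem 3.** There is a five-player game $\mathcal C$ with Cantor question sets, answers in $\mathbb F_5$ and a clopen winning condition, such that $\operatorname{val}(\mathcal C)<1$ and $\operatorname{val}(\mathcal C^{\otimes n})\ge1/5$ for every $n$.

With four players we can handle both small initial values and entanglement.

**Theorem 4.** There are absolute constants $c,\varepsilon_0>0$ with the following property. For all $d\ge2$ and $m\ge1$ there is a four-player game $H_{d,m}$, with $O(dm)$-bit questions and $m$-bit answers, in which the referee checks only the XOR of the answers, and:

- (a) $\operatorname{val}(H_{d,m}^{\otimes n})\ge2^{-m}(1-n^2d\,2^{-d})$ for all $n$;
- (b) $\operatorname{val}(H_{d,m})\le3\cdot2^{-cm}$;
- (c) $\operatorname{val}_{\rm qc}(H_{d,1})\le1-\varepsilon_0$.

By (a) and (c), the entangled and commuting-operator analogues of (1) fail for four players. They also show that the exponent in [6] cannot depend only on the gap and the answer size.

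These results do not decide the weaker conjecture that each fixed finite game decays exponentially at its own rate. They also leave open the entangled analogue of (1) for exactly three players.

### The idea

Baziotis, Chatzinikolaou, Todorov and Turowska [3] treat a tower of finite games as one game on Cantor spaces, whose value is the limit of the finite values. Theorem 3 borrows this setting, with growing question sets and correlated questions. A bound such as (1) survives the limit, so it can be tested on a single Cantor game.

A Cantor game can announce a public label drawn from an atomless measure. Almost surely, no two copies then carry the same label. We design tasks that the players can perform on the data of any copy with a *different* label, but not on the copy's own data. One linear equation, which holds with constant probability, expresses the relevant data of every copy through the other copies. When it holds, all copies are won.

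Theorem 3 implements this directly. Theorems 1 and 4 use large finite sets of labels.

## 2. Three players

Write $\mathbb T=\mathbb R/\mathbb Z$, let $\|\theta\|$ be the distance from $\theta\in\mathbb T$ to $0$, and put $e(\theta)=e^{2\pi i\theta}$. We identify $\mathbb Z_p=\mathbb Z/p\mathbb Z$ with $\{0,\dots,p-1\}$.

### The game $G_N$

1. The referee picks $p$ uniformly among the first $N$ primes, and $x,x'\in\mathbb Z_p$ uniformly. Put
$$z_0=x,\qquad z_1=x',\qquad z_2=x+x'-\kappa p\in\{0,\dots,p-1\},$$
where $\kappa\in\{0,1\}$ is the carry.
2. The referee sets $z=z_s$ for a uniform $s\in\{0,1,2\}$. Independently, the referee picks $y_1,y_2,y_3\in\mathbb Z_p$ uniformly subject to $y_1+y_2+y_3=0$.
3. Alice receives $(p,x,x',y_1)$, Bob receives $(p,z,y_2)$ and Charlie receives $(p,z,y_3)$.
4. Alice answers $a_0,a_1$, Bob answers $b$ and Charlie answers $c$, all in $\frac1{50}\mathbb Z/\mathbb Z$. Define
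$$a_2=a_0+a_1-\kappa y_1/p\in\mathbb T.$$
5. The players win if $\|a_s+b+c\|\le1/20$ for every $s$ with $z_s=z$.

The $N$th prime is $O(N\log N)$, so the questions have $O(\log N)$ bits.

### Winning many copies

Let $n\le\sqrt N$. The primes $p_1,\dots,p_n$ are known to all players and are distinct with probability at least $1/2$. Assume that they are distinct.

Put $Y=\prod_i\mathbb Z_{p_i}$. The three players hold vectors $y^A,y^B,y^C\in Y$ with sum zero. For $l\ne i$, choose an integer $r_{il}$ with $r_{il}p_i\equiv1\pmod{p_l}$. Define homomorphisms $Y\to\mathbb T$ by
$$S(y)=\sum_l\frac{y_l}{p_l},\qquad \phi_i(y)=-\sum_{l\ne i}\frac{r_{il}\,y_l}{p_l}.$$
They satisfy
$$p_i\,\phi_i(y)=\frac{y_i}{p_i}-S(y).\tag{2}$$

In copy $i$, whose data we denote by $x,x',z,\kappa$, the players compute
$$a_0=x\,\phi_i(y^A),\quad a_1=x'\phi_i(y^A),\quad b=z\,\phi_i(y^B),\quad c=z\,\phi_i(y^C),$$
and round each value to a nearest multiple of $1/50$.

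Before rounding, (2) gives $a_2=z_2\,\phi_i(y^A)-\kappa S(y^A)$. Since $\phi_i$ is a homomorphism, whenever $z_s=z$ the sum $a_s+b+c$ equals $0$ or $-S(y^A)$. Rounding changes it by at most $4/100$. So all $n$ copies are won whenever $\|S(y^A)\|\le1/100$.

The value $S(y^A)$ is uniform on $\frac1P\mathbb Z/\mathbb Z$, where $P=\prod_i p_i$. The event therefore has probability $(2\lfloor P/100\rfloor+1)/P\ge1/100$. Hence $\operatorname{val}(G_N^{\otimes n})\ge1/200$.

### Soundness of one copy

We show that a good strategy would split the extension $\mathbb Z_{p^2}\to\mathbb Z_p$. Suppose a strategy loses with probability less than $1/720$, and fix a prime $p$ for which this remains true.

Let $\varepsilon_s(x,x')$ be the probability over $y_1,y_2,y_3$ that $\|a_s+b+c\|>1/20$ when $z=z_s$. Then $\mathbb E(\varepsilon_0+\varepsilon_1+\varepsilon_2)<1/240$. Call $(x,x')$ *good* if $\varepsilon_0+\varepsilon_1+\varepsilon_2\le1/40$. By Markov's inequality, the fraction $\delta$ of bad pairs is less than $1/6$.

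**Step 1: extracting frequencies.** Let $\chi_\xi(y)=e(\xi y/p)$ and $\widehat f(\xi)=\mathbb E\,f\overline{\chi_\xi}$. Regard $B_z=e(b)$ and $C_z=e(c)$ as functions of $y_2$ and $y_3$ respectively. For each $z$, let $\ell(z)\in\mathbb Z_p$ maximise $|\widehat{B_z}|$.

Fix a good pair, and regard $A_s=e(a_s)$ as a function of $y_1$. For each $s$,
$$\operatorname{Re}\sum_\xi\widehat{A_s}(\xi)\widehat{B_{z_s}}(\xi)\widehat{C_{z_s}}(\xi)=\operatorname{Re}\,\mathbb E\,e(a_s+b+c)\ge\frac{39}{40}\cos\frac\pi{10}-\frac1{40}>0.9 .$$
By Cauchy–Schwarz and Parseval,
$$\sum_\xi|\widehat{A_s}(\xi)|^2\,|\widehat{B_{z_s}}(\xi)|^2>0.81 .$$
Both $|\widehat{A_s}|^2$ and $|\widehat{B_{z_s}}|^2$ are probability vectors, so each has an entry above $0.81$. These entries occur at the same frequency, since otherwise the sum would be below $0.19+0.19$. Thus $|\widehat{A_s}(\ell(z_s))|>0.9$. Equivalently, for some $\theta_s$ of modulus one,
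$$\|A_s-\theta_s\chi_{\ell(z_s)}\|_2<\sqrt{0.2}.$$

By the definition of $a_2$ we have $A_0A_1=\chi_\kappa A_2$. Therefore
$$\big\|\theta_0\theta_1\chi_{\ell(x)+\ell(x')}-\theta_2\chi_{\kappa+\ell(z_2)}\big\|_2<3\sqrt{0.2}<\sqrt2 .$$
Distinct characters are orthogonal, so every good pair satisfies
$$\ell(x)+\ell(x')-\ell(z_2)\equiv\kappa\pmod p.\tag{3}$$

**Step 2: the carry cannot be removed.** We use the self-correction argument of Blum, Luby and Rubinfeld [5]; see [8] for its connection with carries.

Define $\varphi:\mathbb Z_p\to\mathbb Z_{p^2}$ by $\varphi(x)=x-p\,\ell(x)$. By (3), every good pair satisfies $\varphi(x)+\varphi(x')=\varphi(x+x')$, where arguments are now added in $\mathbb Z_p$.

Fix $h\in\mathbb Z_p$. With probability at least $1-2\delta>2/3$ over $x,x'$,
$$\varphi(x+h)+\varphi(x')=\varphi(x+x'+h)=\varphi(x)+\varphi(x'+h).$$
Fixing a suitable $x'$, we find $g(h)\in\mathbb Z_{p^2}$ such that $\varphi(x+h)-\varphi(x)=g(h)$ for more than two thirds of all $x$.

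Given $h,h'$, some $x$ satisfies this equation at each of $(x,h)$, $(x+h,h')$ and $(x,h+h')$. Hence $g(h+h')=g(h)+g(h')$, and so $p\,g(1)=0$ in $\mathbb Z_{p^2}$. But $\varphi(x)\equiv x\pmod p$ gives $g(1)\equiv1\pmod p$, a contradiction. This proves Theorem 1. ∎

### Proof of Corollary 2

With probability $1/(2N)$, replace the questions of $G_N$ by a uniform element of the product of the three question sets. Accept automatically on triples outside the original support.

The new game has full support, question probabilities at least $N^{-O(1)}$, and value at most $1-1/1440$. For $n\le\sqrt N$, no copy is replaced with probability at least $1/2$, so the repeated value is at least $1/400$. For general $n$, play separately on blocks of at most $\lfloor\sqrt N\rfloor$ copies. ∎

## 3. A Cantor game that never decays

### Two tools

The remaining games have a public label $\tau$ and answers in a finite field $\mathbb K$. The answers must sum to a product $ab$, where $a,b\in\mathbb K$ are functions of the questions and $b$ is uniform given $\tau$.

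Consider two copies with fixed labels. Call a function of their questions *local* if it is a sum of terms, each depending only on one player's two questions. Call an ordered pair of labels *compatible* if $a_1b_2$ is local, where the subscripts indicate the copy.

**Lemma 5.** The value of the $n$-fold repetition of such a game is at least
$$|\mathbb K|^{-1}\Pr\big[(\tau_i,\tau_l)\text{ is compatible for all }i\ne l\big].$$

*Proof.* When the labels are compatible, the players can make their answers in copy $i$ sum to $-\sum_{l\ne i}a_ib_l$. With probability $1/|\mathbb K|$ we have $\sum_lb_l=0$. In that case the sum equals $a_ib_i$ for every $i$. ∎

Compatibility will come from one identity. For a bilinear form $B$ and linear maps $T,T'$, expansion gives
$$\begin{aligned}B(u,T'v')-B(Tu,v')={}&B(u+Tv,\;u'+T'v')-B(T(u+v),\;u'+v')\\&-B(u-Tu,\;u')-B(Tv,\;T'v'-v').\end{aligned}\tag{4}$$
So the left side is local whenever four players hold, respectively,
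$$(u,u'),\qquad(v,v'),\qquad(u+v,\,u'+v'),\qquad(u+Tv,\,u'+T'v').$$

### The game $\mathcal C$

Let $\Omega=\mathbb F_5^{\mathbb Z}$, with Haar measure and shift $(Sv)_k=v_{k+1}$. The label $\tau$ is uniform in $\{2,3\}^{\mathbb Z}$ and acts on $\Omega$ by $(\tau v)_k=\tau_kv_k$.

The referee draws $q=(u,v,u',v')\in\Omega^4$ uniformly. Player $j$ receives $\tau$ and $L_jq\in\Omega^2$, where
$$L_1q=(u,u'),\qquad L_2q=(v,v'),\qquad L_3q=(u+v,\,u'+v'),$$
$$L_4q=(u+Sv,\;u'+S^{-1}v'),\qquad L_5q=(u+\tau v,\;u'+\tau v').$$
The players win if their answers sum to $u_0v'_0$ in $\mathbb F_5$.

Let $\mathcal C_R$ be the finite game in which the players see only the coordinates in $[-R,R]$ of their questions. Measurable finite-valued functions can be approximated in measure by functions of finitely many coordinates. Hence, for each $n$,
$$\operatorname{val}(\mathcal C_R^{\otimes n})\uparrow\operatorname{val}(\mathcal C^{\otimes n})\qquad(R\to\infty).\tag{5}$$
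This resembles the limit principle of [3].

### Distinct labels are compatible

Take $u,v$ from a copy with label $\tau$, and $u',v'$ from a copy with label $\sigma\ne\tau$.

Apply (4) with $(T,T')=(\tau,\sigma)$ and $B(x,y)=x_ky_k$. It shows that $(\sigma_k-\tau_k)u_kv'_k$ is local. So $u_kv'_k$ is local for some $k$.

Now apply (4) with $(T,T')=(S,S^{-1})$ and $B(x,y)=x_ky_{k+1}$. It shows that $u_kv'_k-u_{k+1}v'_{k+1}$ is local for every $k$. By telescoping, $u_0v'_0$ is local.

The construction is measurable in the labels if we use the first index at which they differ, in a fixed enumeration of $\mathbb Z$. Independent labels are almost surely distinct, so Lemma 5 gives $\operatorname{val}(\mathcal C^{\otimes n})\ge1/5$ for all $n$.

### Soundness of one copy

We need a standard low-degree test (compare [1]), and include its proof. Write $\Delta_hf(w)=f(w+h)-f(w)$. By the Schwartz–Zippel lemma, a nonzero polynomial of degree at most $3$ over $\mathbb F_5$ is nonzero on at least $2/5$ of its inputs.

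**Lemma 6.** For $0\le r\le3$ and $0<\delta\le1/20$ there is $\eta>0$, independent of $D$, with the following property. If $f:\mathbb F_5^D\to\mathbb F_5$ satisfies
$$\Pr_{w,h_0,\dots,h_r}[\Delta_{h_0}\cdots\Delta_{h_r}f(w)\ne0]\le\eta,$$
then $f$ agrees with a polynomial of degree at most $r$ outside a $\delta$ fraction of inputs.

*Proof.* For $r=0$, take $\eta=\delta$.

Let $r\ge1$ and let $\eta$ be small. By Markov's inequality and induction, for more than half of all $h$ the function $\Delta_hf$ is $\delta/2$-close to a polynomial of degree at most $r-1$. Every vector is a sum of two such $h$, and
$$\Delta_{h+h'}f(w)=\Delta_hf(w)+\Delta_{h'}f(w+h).$$
So every $\Delta_hf$ is $\delta$-close to a polynomial $P_h$ of degree at most $r-1$.

Since $3\delta<2/5$, the identity $P_{h+h'}(w)=P_h(w)+P_{h'}(w+h)$ holds everywhere. Put $P(h)=P_h(0)$. Then $\Delta_{h'}P=P_{h'}$ for all $h'$, so $P$ has degree at most $r$. The case $r=0$, applied to $f-P$, finishes the proof. ∎

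Suppose that $\operatorname{val}(\mathcal C)=1$, and let $\varepsilon>0$ be small. By (5), there are a label $\tau$ and functions $f_j:\Omega^2\to\mathbb F_5$, each depending on finitely many coordinates, such that
$$\sum_jf_j(L_jq)=u_0v'_0\tag{6}$$
with probability at least $1-\varepsilon$.

For $i\ne j$, the map $L_j$ sends $\ker L_i$ onto $\Omega^2$. This amounts to the surjectivity on $\Omega$ of $1$, $\tau$, $\tau-1$, $S^{\pm1}$, $S^{\pm1}-1$ and $S^{\pm1}-\tau$. The first four are invertible. The last two give first-order recurrences with nonzero coefficients, which can be solved in both directions.

Fix $j$, and choose independent Haar-random $r_i\in\ker L_i$ for the four indices $i\ne j$. Difference (6) along these four directions. This removes every $f_i$ with $i\ne j$, and also the quadratic right side. So a uniformly random fourth difference of $f_j$ vanishes with probability at least $1-16\varepsilon$.

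For small $\varepsilon$, Lemma 6 makes each $f_j$ $\frac1{20}$-close to a polynomial $P_j$ of degree at most $3$ in finitely many variables. Taking also $\varepsilon+5/20<2/5$, we obtain the polynomial identity
$$\sum_jP_j(L_jq)=u_0v'_0 .$$

Keep the terms of degree one in $(u,v)$ and degree one in $(u',v')$. This gives finitely supported bilinear forms $B_j$ on $\Omega\times\Omega$ with $\sum_jB_j(L_jq)=u_0v'_0$. Evaluate at $q=(x,0,0,y)$ and at $q=(0,x,y,0)$, and subtract:
$$B_4(x,S^{-1}y)-B_4(Sx,y)+B_5(x,\tau y)-B_5(\tau x,y)=x_0y_0 .$$

Put $x=y=\mathbf e_k$, the $k$th coordinate vector, and sum over $k\in\mathbb Z$. Only finitely many terms are nonzero. The $B_5$ terms cancel for each $k$, and the $B_4$ terms give
$$\sum_kB_4(\mathbf e_k,\mathbf e_{k+1})-\sum_kB_4(\mathbf e_{k-1},\mathbf e_k)=0 .$$
The right side sums to $1$. This contradiction proves Theorem 3. ∎

## 4. Four players

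### The game $H_{d,m}$

Let $F=\mathbb F_{2^d}$, with trace $\lambda:F\to\mathbb F_2$. Identify $\mathbb K=\mathbb F_{2^m}$ linearly with $\mathbb F_2^m$, and let $\Lambda:F^m\to\mathbb K$ apply $\lambda$ to each coordinate. Put $W=F^m\times F^m$.

The label $\tau$ is uniform in $F\setminus\{0,1\}$. The referee draws $q=(U,V)\in W^2$ uniformly, and we write $U=(u,u')$ and $V=(v,v')$. Player $j$ receives $\tau$ and $L_jq$, where
$$L_1q=U,\qquad L_2q=V,\qquad L_3q=U+V,\qquad L_4q=U+\tau V .$$
The answers lie in $\mathbb K$ and must sum to $\Lambda(u)\Lambda(v')$.

For $i\ne j$, the map $(L_i,L_j):W^2\to W^2$ is bijective. In particular, $L_j$ maps $\ker L_i$ bijectively onto $W$.

We give $W$ the nondegenerate $\mathbb F_2$-valued pairing $\langle\xi,y\rangle=\lambda(\sum_a\xi_ay_a)$. Multiplication by $\tau$ is self-adjoint for this pairing. For a polynomial $\Phi$ of degree at most two over $\mathbb F_2$, we write
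$$\partial\Phi(q,q')=\Phi(q+q')+\Phi(q)+\Phi(q')+\Phi(0)$$
for its polar form, which is symmetric and bilinear.

### Proof of (a)

Suppose $\tau$ and $\sigma$ have different minimal polynomials over $\mathbb F_2$. On the space of $\mathbb F_2$-bilinear forms on $F^m\times F^m$, consider the linear map
$$B\longmapsto B(\cdot,\sigma\,\cdot)-B(\tau\,\cdot,\cdot).$$
If $B$ lies in its kernel and $f$ is the minimal polynomial of $\tau$, then $B(x,f(\sigma)y)=B(f(\tau)x,y)=0$. Since $f(\sigma)\ne0$, this forces $B=0$. The map is therefore bijective.

By (4), every bilinear form in $u$ from the first copy and $v'$ from the second is local. So $(\tau,\sigma)$ is compatible.

Two independent labels have the same minimal polynomial with probability at most $d/(2^d-2)\le2d\,2^{-d}$. A union bound and Lemma 5 give (a). ∎

### Proof of (b)

For $g:\mathbb F_2^D\to[-1,1]$, the Gowers norm is defined by
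$$\|g\|_{U^3}^8=\mathbb E\prod_{I\subseteq\{1,2,3\}}g\Big(w+\sum_{i\in I}h_i\Big).$$
We use the polynomial inverse theorem of Gowers, Green, Manners and Tao [11].

> There is an absolute constant $C$ such that, if $\|g\|_{U^3}\ge\eta$, then $|\mathbb E\,g\,(-1)^P|\ge(\eta/2)^C$ for some polynomial $P$ of degree at most two.

Fix $\tau$ and a strategy, and expand the winning probability in the additive characters of $\mathbb K$. The trivial character contributes $2^{-m}$. Each other character contributes at most $2^{-m}\delta$, where
$$\delta=\Big|\mathbb E\,(-1)^{\beta(q)}\prod_jf_j(L_jq)\Big|,\qquad\beta(U,V)=\sum_{a,b}M_{ab}\,\lambda(u_a)\lambda(v'_b).$$
Here the $f_j$ are $\pm1$-valued. The $m\times m$ matrix $M$ over $\mathbb F_2$ is invertible because $\mathbb K$ is a field. It suffices to prove $\delta\le2\cdot2^{-cm}$ for some absolute $0<c\le1$.

Put $g(w)=\mathbb E\big[(-1)^{\beta(q)}\prod_{j\ne1}f_j(L_jq)\mid L_1q=w\big]$. Then
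$$\delta^2\le\|g\|_2^2=\mathbb E\,(-1)^{\beta(q)}g(L_1q)\prod_{j\ne1}f_j(L_jq)\le\|g\|_{U^3}.$$
For the last step, apply Cauchy–Schwarz along $\ker L_2$, $\ker L_3$ and $\ker L_4$ in turn. This removes $f_2,f_3,f_4$. Third differences of $\beta$ vanish, and $L_1$ maps each kernel onto $W$, so what remains is $\|g\|_{U^3}$.

By the inverse theorem, we can replace $f_1$ by a quadratic phase $(-1)^{P_1}$ and keep correlation at least $(\delta^2/2)^C$. Do the same for $f_2,f_3,f_4$ in turn. We obtain a quadratic polynomial $\Phi=\beta+\sum_jP_j\circ L_j$ with
$$|\mathbb E(-1)^\Phi|\ge(\delta/2)^{C'}$$
for an absolute $C'\ge1$. If $\rho$ is the rank of $\partial\Phi$, squaring the expectation gives $|\mathbb E(-1)^\Phi|^2\le2^{-\rho}$. It remains to prove $\rho\ge m$.

Write $B_j=\partial P_j$. The form
$$R(x,y)=\partial\Phi\big((x,0),(0,y)\big)=\beta(x,y)+B_3(x,y)+B_4(x,\tau y)$$
has rank at most $\rho$. Since the $B_j$ are symmetric, the form
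$$R(x,y)+R(y,x)=\beta(x,y)+\beta(y,x)+B_4(x,\tau y)+B_4(\tau x,y)\tag{7}$$
has rank at most $2\rho$.

Use the pairing to identify bilinear forms on $W$ with $W\otimes_{\mathbb F_2}W$, and apply the natural map to $W\otimes_FW$. Simple tensors map to simple tensors, so the image of (7) has $F$-rank at most $2\rho$. The last two terms of (7) cancel in the image. The first two give the matrix
$$\begin{pmatrix}0&M\\M^{\mathsf T}&0\end{pmatrix},$$
which has rank $2m$. Thus $\rho\ge m$, and (b) follows with $c=1/(2C')$. ∎

### Proof of (c)

Now $m=1$, $W=F^2$ and $\beta(U,V)=\lambda(u)\lambda(v')$. Put $\gamma(x,y)=\beta(x,y)+\beta(y,x)$.

The group $\mathrm{SL}_3(\mathbb F_2[t])$ is a lattice in $\mathrm{SL}_3(\mathbb F_2((t^{-1})))$, so it has Kazhdan's property (T) [4, §§1.4 and 1.7]. It is generated by the finite set $\Sigma$ of elementary matrices $e_{ij}(1)$ and $e_{ij}(t)$, $i\ne j$. Consequently there is an absolute constant $K$ such that, for every unitary representation $\pi$, vector $\Psi$ and group element $g$,
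$$\|\pi(g)\Psi-\Psi\|\le K\max_{s\in\Sigma}\|\pi(s)\Psi-\Psi\|.\tag{8}$$

Fix $\tau$ and a commuting-operator strategy, with unit vector $\psi\in\mathcal H$ and algebras $\mathcal M_1,\dots,\mathcal M_4$. Let $A_j(w)\in\mathcal M_j$ be player $j$'s observable on question $w$. The winning probability is affine in each observable, and a self-adjoint contraction is an average of self-adjoint unitaries in the same algebra. So we may assume $A_j(w)^2=1$.

Let $\varepsilon$ be the losing probability. The unitaries
$$Z(q)=(-1)^{\beta(q)}\prod_jA_j(L_jq)$$
satisfy $\mathbb E\|Z(q)\psi-\psi\|^2=4\varepsilon$.

**Step 0: rules for approximate identities.** For random unitaries $X,Y$, write $X\approx Y$ if
$$\big(\mathbb E\|X\psi-Y\psi\|^2\big)^{1/2}=O(\sqrt\varepsilon)$$
with an absolute implied constant. We use only a bounded number of steps. The relation is preserved by left multiplication by any random unitary, whether or not it is independent of $X,Y$. In particular, $X\approx1$ and $Y\approx1$ imply $XY\approx1$.

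For $J\subseteq\{1,2,3\}$, call a random unitary $X\in\mathcal M_4$ *$J$-mirrored* if $X\approx X'$ for some random unitary $X'$ in the algebra generated by the $\mathcal M_j$ with $j\in J$. Auxiliary randomness is allowed in $X'$. Then $YX\approx X'Y$ for every random unitary $Y\in\mathcal M_4$. This gives three rules.

- Products and inverses of mirrored unitaries are mirrored.
- A relation $Y_1\approx Y_2$ in $\mathcal M_4$ may be multiplied on the right by a mirrored unitary.
- If $X$ and $Y$ are mirrored on disjoint sets, then $XY\approx Y'X'=X'Y'\approx YX$.

The last rule is the familiar use of an extra player to enforce commutation; compare [16].

**Step 1: second differences.** Define
$$D_j(w;x,y)=A_j(w)\,A_j(w+y)\,A_j(w+y+x)\,A_j(w+x).$$
Let $\{i,i',j\}=\{1,2,3\}$, and let $r\in\ker L_i$ and $r'\in\ker L_{i'}$ be independent of the uniform $q$. In the product $Z(q)Z(q+r)Z(q+r+r')Z(q+r')$, the operators of players $i$ and $i'$ cancel. Hence
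$$(-1)^{\partial\beta(r,r')}\,D_j(L_jq;L_jr',L_jr)\,D_4(L_4q;L_4r',L_4r)\approx1.\tag{9}$$

In Steps 1 and 2, the vectors $w,x,x',y,y'$ are independent and uniform in $W$. Choose $r,r'$ in (9) with $L_4r=y$ and $L_4r'=x$, and take $L_4q=w$. Then $D_4(w;x,y)$ is $\{j\}$-mirrored, for each $j=1,2,3$.

The mirror depends only on $(L_jq,x,y)$, which is independent of $w$. So $D_4(w;x,y)\approx D_4(w_0;x,y)$ for an independent uniform $w_0$. By averaging, fix a value of $w_0$ for which this holds, and put
$$D(x,y)=D_4(w_0;x,y).$$

Then $D(x,y)\approx D_4(w;x,y)$, and $D(x,y)$ is mirrored by each of the other three players separately. Therefore any two such operators commute up to $\approx$, provided each pair of arguments is uniform in $W^2$. The two pairs need not be independent.

**Step 2: four relations.** We claim that
$$D(x+x',y)\approx D(x,y)D(x',y),\qquad D(x,y)^2\approx1,\tag{10}$$
$$D(x,y+y')\approx D(x,y')D(x,y),\tag{11}$$
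$$D(x,\tau y)\approx(-1)^{\gamma(x,y)}D(\tau x,y).\tag{12}$$

The first relation in (10) follows from the exact identity
$$D_4(w;x+x',y)=D_4(w;x,y)\,D_4(w+x;x',y).$$
Applying that relation twice gives $D(x,y)\approx D(x+x',y)D(x',y)\approx D(x,y)D(x',y)^2$. Cancelling on the left gives the second relation in (10).

For (11), put $X=A_4(w)A_4(w+y)$. We have the exact identity
$$D_4(w;x,y+y')=X\,D_4(w+y;x,y')\,X^{-1}\,D_4(w;x,y).$$
The relation $Z(q)Z(q+r)\approx1$, with $r\in\ker L_1$ and $L_4r=y$, shows that $X$ is $\{2,3\}$-mirrored. The operator $D_4(w+y;x,y')$ is $\{1\}$-mirrored. So these two commute up to $\approx$, and (11) follows.

For (12), apply (9) with $(r,r')=((0,y),(x,0))$ and with $(r,r')=((y,0),(0,x))$. This gives
$$(-1)^{\beta(x,y)}D_4(L_4q;x,\tau y)\approx D_3(L_3q;x,y)^{-1}\approx(-1)^{\beta(y,x)}D_4(L_4q;\tau x,y),$$
which proves (12).

**Step 3: a representation.** Define the $\mathbb F_2$-linear map $\Gamma:W\to W$ by $\langle\Gamma x,y\rangle=\gamma(x,y)$. Make $\widetilde W=W\oplus W$ an $\mathbb F_2[t]$-module by
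$$t\cdot(x,\xi)=(\tau x,\;\tau\xi+\Gamma x).$$
For $f=\sum_af_at^a$ we then have
$$f\cdot(x,\xi)=\big(f(\tau)x,\;f(\tau)\xi+\Gamma_fx\big),\qquad\Gamma_f=\sum_{a,b\ge0}f_{a+b+1}\,\tau^a\,\Gamma\,\tau^b .$$
In particular, $\Gamma_1=0$ and $\Gamma_t=\Gamma$.

The group $\mathrm{SL}_3(\mathbb F_2[t])$ permutes $\widetilde W^3$, so it acts unitarily on the $\mathcal H$-valued functions on this set. Take the Fourier transform in the three $\xi$ variables. We obtain a unitary representation $\pi$ on $L^2(W^3\times W^3;\mathcal H)$, with uniform probability measure, satisfying
$$\big(\pi(e_{ij}(f))\Phi\big)(\mathbf x,\mathbf y)=(-1)^{\langle\Gamma_fx_j,\,y_i\rangle}\,\Phi(\mathbf x',\mathbf y').\tag{13}$$
Here $x'_i=x_i+f(\tau)x_j$ and $y'_j=y_j+f(\tau)y_i$, and all other entries are unchanged.

Consider the vector
$$\Psi(\mathbf x,\mathbf y)=D(x_1,y_1)D(x_2,y_2)D(x_3,y_3)\psi .$$
Let $f\in\{1,t\}$ and $a=f(\tau)\in\{1,\tau\}$. By (10)–(12) and approximate commutation,
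$$\begin{aligned}D(x_i+ax_j,\,y_i)\,D(x_j,\,y_j+ay_i)&\approx D(x_i,y_i)D(x_j,y_j)\,D(ax_j,y_i)D(x_j,ay_i)\\&\approx(-1)^{\langle\Gamma_fx_j,\,y_i\rangle}D(x_i,y_i)D(x_j,y_j).\end{aligned}$$
Multiply by the remaining factor of $\Psi$ and reorder the factors. By (13), this gives
$$\|\pi(s)\Psi-\Psi\|=O(\sqrt\varepsilon)\qquad(s\in\Sigma).\tag{14}$$

**Step 4: an element that moves $\Psi$.** Let $f$ be the minimal polynomial of $\tau$ over $\mathbb F_2$. Since $f(\tau)=0$, formula (13) shows that $\pi(e_{12}(f))$ is multiplication by $(-1)^{\langle\Gamma_fx_2,y_1\rangle}$.

This bilinear form is nonzero. Indeed, for $x=(u,0)$ and $y=(0,v')$,
$$\langle\Gamma_fx,y\rangle=\sum_{0\le a,b<\deg f}f_{a+b+1}\,\lambda(\tau^bu)\,\lambda(\tau^av').$$
The functionals $\lambda(\tau^a\,\cdot)$ with $a<\deg f$ are linearly independent, and the coefficient at $(a,b)=(0,\deg f-1)$ is $1$.

A nonzero bilinear form over $\mathbb F_2$ equals $1$ with probability at least $1/4$. Every $\Psi(\mathbf x,\mathbf y)$ is a unit vector, so
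$$\|\pi(e_{12}(f))\Psi-\Psi\|^2\ge4\cdot\tfrac14=1 .$$
Together with (8) and (14), this gives $1\le O(\sqrt\varepsilon)$, with a constant independent of $d$ and $\tau$. Hence $\varepsilon\ge\varepsilon_0$ for an absolute $\varepsilon_0>0$. This proves (c) and completes the proof of Theorem 4. ∎

## References

1. N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn, D. Ron, *Testing Reed–Muller codes*, IEEE Trans. Inform. Theory 51 (2005).
2. M. Bavarian, T. Vidick, H. Yuen, *Anchored parallel repetition for nonlocal games*, arXiv:1509.07466.
3. G. Baziotis, A. Chatzinikolaou, I. G. Todorov, L. Turowska, *Cantor correlations I. Operator systems and Cantor games*, arXiv preprint (2025).
4. B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.
5. M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).
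6. M. Braverman, D. Minzer, *Parallel repetition for k-player XOR games*, arXiv:2610.30455.
7. K.-M. Chung, X. Wu, H. Yuen, *Parallel repetition for entangled k-player games via fast quantum search*, arXiv:1501.00033.
8. P. Diaconis, X. Shao, K. Soundararajan, *Carries, group theory, and additive combinatorics*, Amer. Math. Monthly 121 (2014).
9. I. Dinur, P. Harsha, R. Venkat, H. Yuen, *Multiplayer parallel repetition for expanding games*, arXiv:1610.08349.
10. U. Feige, O. Verbitsky, *Error reduction by parallel repetition: a negative result*, Combinatorica 22 (2002).
11. W. T. Gowers, B. Green, F. Manners, T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025); arXiv:2311.05762.
12. J. Hązła, T. Holenstein, A. Rao, *Forbidden subgraph bounds for parallel repetition and the density Hales–Jewett theorem*, arXiv:1604.05757.
13. T. Holenstein, *Parallel repetition: simplification and the no-signaling case*, Theory of Computing 5 (2009).
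14. J. Holmgren, L. Yang, *The parallel repetition of non-signaling games: counterexamples and dichotomy*, STOC 2019.
15. R. Jain, *Parallel repetition for entangled games via conditional relative entropy*, arXiv:2610.21410.
16. J. Kempe, H. Kobayashi, K. Matsumoto, B. Toner, T. Vidick, *Entangled games are hard to approximate*, SIAM J. Comput. 40 (2011).
17. K. Mittal, *Multiplayer parallel repetition is the same as high-dimensional extremal combinatorics*, ECCC TR25-161 (2025).
18. R. Raz, *A parallel repetition theorem*, SIAM J. Comput. 27 (1998).
19. O. Verbitsky, *Towards the parallel repetition conjecture*, Theoret. Comput. Sci. 157 (1996).
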